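\documentclass[twocolumn,amsmath,amssymb]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\eop}{\hfill$\square$}

\begin{document}

\title{Insecurity of single-qubit position-based quantum cryptography\\ against a constant amount of entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In the position-based quantum cryptography protocol studied by Lau and Lo, a qubit must be measured in a basis drawn from the whole Bloch sphere. The known attacks on this protocol consume more and more entanglement as their error $\varepsilon$ is reduced. Here we show that sixteen EPR pairs suffice for every $\varepsilon>0$, if one cheater may send the other $O(\log 1/\varepsilon)$ qubits during the attack. The cheating is perfect whenever the angles of the basis are rational multiples of $\pi$. When the bases lie on a great circle, two EPR pairs suffice and one does not. The quantum message is essential: without it, no entangled state of fixed dimension drives the error to zero. More generally, we prove that every bipartite channel can be implemented non-locally, to any accuracy, with an amount of entanglement that does not depend on the accuracy. For two-qubit gates seven EPR pairs are enough.
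\end{abstract}

\maketitle

\section{Introduction\label{intro}}

A geographical position is an attractive credential, but a hard one to check. Classical signals cannot check it, because cheaters on either side of the claimed position can copy and forward whatever they intercept \cite{CGMO}. Position-based quantum cryptography (PBQC) replaces some of the signals by qubits. It can be secure against unentangled cheaters, but not against cheaters with unlimited entanglement \cite{Buhrman}. How much entanglement, then, does it take to cheat a given protocol?

We ask this question of one of the oldest proposals. Lau and Lo \cite{LauLo} showed that the first PBQC protocols fall to teleportation attacks, because Pauli errors map their codewords to codewords. As a remedy they considered a \emph{modified protocol}, also proposed by Kent, Munro and Spiller \cite{KMS}, in which a bit is encoded along an arbitrary axis of the Bloch sphere. Their own attack succeeds against it about $85\%$ of the time. They proved that cheaters who measure an entangled pair of two- or three-level systems cannot succeed with certainty, and they conjectured that the protocol is unconditionally secure.

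Approximate attacks on every protocol were soon found \cite{Buhrman}, building on Ref.~\cite{Vaidman}. Their cost has since been lowered, but it still diverges as the error $\varepsilon$ goes to zero. At fixed input size, port-based teleportation needs $O(\varepsilon^{-1/2})$ ebits \cite{BK,Christandl}. For controlled unitaries and two-qubit gates, $O(\log 1/\varepsilon)$ ebits suffice \cite{YGC,GC}. Exact attacks are known for special angles and circuits, with a resource that depends on the angle or on the circuit \cite{YGC,CL,Speelman,Olivo}. With two ebits, Olivo \textit{et al.} \cite{Olivo} brought the error down to about $5\times10^{-3}$ for every protocol that uses just two bases.

In the other direction, Miller and Alnawakhtha \cite{MA} proved that a strategy whose registers have fixed finite dimensions can be perfect for only finitely many bases of the modified protocol. Folkertsma \textit{et al.} \cite{FGMS} proved a counterpart for bipartite unitaries. Taken together, these results suggest that the reference stations can raise the entanglement cost of cheating without limit, simply by tolerating less error.

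This paper has three objectives. First, we show that the suggestion is false. Sixteen EPR pairs cheat the modified protocol with arbitrarily small error, and two are enough if the axis lies on a great circle. The no-go theorems of Refs.~\cite{MA,FGMS} fix the size of the messages as well as the entanglement, and in our attacks only a message grows. Second, we show that the same holds, with a larger constant, for every bipartite channel. Third, we show that neither the quantum message nor the second EPR pair can be dispensed with.

Quantum messages are already known to help cheaters \cite{ABSV}. The work closest in spirit to ours is that of Bogner, reported in Ref.~\cite{May}, who performs any $f$-routing task perfectly with linear entanglement and exponential communication. There the entanglement grows with the length of the classical inputs. Here it is independent of the number of digits in which the basis is specified.

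Section~\ref{protocol} describes the protocol and the tools of the cheaters. Section~\ref{planar} treats axes on a great circle, and Section~\ref{sphere} the whole sphere. In Section~\ref{principle} we extend the method to arbitrary channels. Section~\ref{security} proves security against weaker cheaters, and Section~\ref{summary} lists what remains open.

\section{PBQC protocol and cheating model\label{protocol}}

\subsection{The modified protocol}

Two reference stations $V_1$ and $V_2$ lie on a line, with the authorized receiver between them.

\textit{Step 1.} The stations agree secretly on a uniformly random bit $u$ and on a random axis $\vec n$ with polar angle $\theta$ and azimuth $\phi$. Let
\begin{equation}
|v_0\rangle=\cos\tfrac{\theta}{2}\,|0\rangle+e^{i\phi}\sin\tfrac{\theta}{2}\,|1\rangle ,
\end{equation}
and let $|v_1\rangle$ be the orthogonal state.

\textit{Step 2.} $V_1$ sends the qubit $|v_u\rangle$ and $V_2$ sends the angles, timed to meet at the receiver.

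\textit{Step 3.} The receiver measures along $\vec n$ and returns $u$ to both stations, which check its value and arrival time.

In the \emph{planar case} the axis is confined to a publicly known great circle, which we take to be the equator. This case includes every protocol with only two bases.

\subsection{The cheaters}

We use the standard model \cite{Buhrman}. Cheater $B_1$ intercepts the qubit and cheater $B_2$ intercepts the angles. Each acts locally on his input and on his part of a state shared in advance. The timing then allows one simultaneous exchange of messages, which may be quantum. Finally each cheater answers the station on his side. They \emph{fail} if either answer differs from $u$. All quantum systems are finite dimensional. The cost of an attack in ebits is the binary logarithm of the Schmidt rank of the shared state, which is maximally entangled in all our attacks.

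\begin{theorem}\label{main}
Let $q$ be a positive integer. Cheaters who share sixteen EPR pairs, or two in the planar case, can fail with probability at most $(\pi/2q)^2$ for every axis. They never fail if $\theta$ and $\phi$ are multiples of $\pi/q$. The operation of $B_1$ before the exchange does not depend on $q$, his message is classical, and the message of $B_2$ contains $O(\log 2q)$ qubits.
\end{theorem}

Since $B_2$ may choose $q$ after seeing the angles, one fixed resource cheats perfectly on the dense set of bases whose angles are rational multiples of $\pi$.

\subsection{Programs and frames}

Let $M_1$ and $M_2$ be two copies of a space $\cH$, and let $|\Phi\rangle\propto\sum_i|i\rangle|i\rangle$ be their maximally entangled state. A \emph{program} is a family of unitaries $A_j$ on $\cH$, indexed by $j\in J$, with $\Tr A_j^\dag A_k=0$ for $j\neq k$. The vectors $(A_j\otimes I)|\Phi\rangle$ are orthonormal. So $B_2$ can turn a shared maximally entangled state of rank $|J|$, by a local isometry, into
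\begin{equation}\label{program}
\frac{1}{\sqrt{|J|}}\sum_{j\in J}|j\rangle_W\otimes(A_j\otimes I)|\Phi\rangle_{M_1M_2},
\end{equation}
where $W$ is the share of $B_1$. He sends $M_1$ and a description of the program to $B_1$, and keeps $M_2$. The cost is $\log_2|J|$ ebits, whatever the dimension of $\cH$. To make a family of unitaries orthogonal we often multiply it by Pauli $Z$ operators on extra qubits, which we call \emph{tags}.

Meanwhile $B_1$ acts on his input $Q$ and on $W$, measures $W$ completely, and sends the outcomes to $B_2$. For each list of outcomes, an input $|\psi\rangle$ becomes $K|\psi\rangle|\Phi\rangle$ for some operator $K$ on $QM_1$. If the program is a product $A'_{j'}A_j$ and $B_1$ uses $j$ before $j'$, the two operators $K$ multiply in the same order.

Suppose that $J$ is an abelian group and that $\{G_x\}$ is a projective measurement of $B_1$ with labels $x\in J$. He can subtract $x$ coherently from $W$ and then measure $W$. For outcome $c$ this gives
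\begin{equation}\label{query}
K\propto\sum_x G_x\otimes A_{c+x}.
\end{equation}
We call this a \emph{query}. A \emph{reflection} is a unitary $R$ with $R^2=I$, and we write $R_{[x]}=[I+(-1)^xR]/2$ for $x=0,1$. A query with a Pauli operator $G$ is one with $G_x=G_{[x]}$.

We say that the cheaters have a \emph{framed implementation} of a unitary $U$ on $Q$ if, for every list of outcomes,
\begin{equation}\label{framed}
K\propto\sum_P PU\otimes\Pi_P\Gamma .
\end{equation}
Here $P$ runs over the Pauli operators modulo phases, $\Gamma$ is unitary, and $\{\Pi_P\}$ is a projective measurement on $\cH$, called the \emph{frame}. Both $\Gamma$ and the frame may depend on the program and the outcomes.

A framed implementation is all that the cheaters need. We have
\begin{equation}
(\Pi_P\Gamma\otimes I)|\Phi\rangle=\big(\Gamma\otimes(\Gamma^\dag\Pi_P\Gamma)^T\big)|\Phi\rangle .
\end{equation}
Hence, after the exchange, $B_1$ can measure $\{\Pi_P\}$ on $M_1$ and $B_2$ can measure $\{(\Gamma^\dag\Pi_P\Gamma)^T\}$ on $M_2$. They obtain the same $P$, and $Q$ is left in the state $PU|\psi\rangle$. So $B_1$ may distribute the qubits of $Q$ in the exchange, and each cheater later corrects the ones he holds. Alternatively $B_1$ may measure them in a Pauli basis and send the results, which both cheaters correct.

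Two facts about Eq.~(\ref{framed}) will be used repeatedly. The form survives multiplication by a unitary of $\cH$ on either side, and on the right this leaves the frame unchanged. The form also holds whenever $K\propto\sum_i P_iU\otimes J_i$, where the $P_i$ are Pauli operators and the $J_i$ are partial isometries with
\begin{equation}\label{partial}
\sum_iJ_i^\dag J_i=\sum_iJ_iJ_i^\dag=I .
\end{equation}
Indeed, absorb all phases into the $J_i$, put $\Gamma=\sum_iJ_i$, and let $\Pi_P$ be the sum of the $J_iJ_i^\dag$ with $P_i=P$.

\section{Cheating in the planar case\label{planar}}

Call a program $A_0,\ldots,A_3$ an \emph{$\alpha$-cycle} if
\begin{equation}\label{cycle}
A_j^\dag A_{j+1}=e^{i\alpha}R_j\qquad(j\in\mathbb{Z}_4)
\end{equation}
for some reflections $R_j$. Going once around the cycle gives $R_0R_1R_2R_3=e^{-4i\alpha}I$. Halmos and Kakutani showed that every unitary in infinite dimension is a product of four reflections \cite{HK}, and Radjavi gave a version for matrices \cite{Radjavi}. We need only the following explicit instance.

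\begin{lemma}\label{lemcycle}
If $\alpha$ is a multiple of $\pi/q$, there is an $\alpha$-cycle on a space of dimension $4q$.
\end{lemma}

\textit{Proof.} Put $\zeta=e^{-4i\alpha}$ and $\omega=\zeta^2$, so that $\omega^q=1$. For $k\in\mathbb{Z}_q$ let
\begin{equation}
\hat x|k\rangle=|k+1\rangle,\quad \hat z|k\rangle=\omega^k|k\rangle,\quad \hat r|k\rangle=|{-k}\rangle .
\end{equation}
Then $\hat z\hat x=\omega\hat x\hat z$, and conjugation by $\hat r$ inverts $\hat x$ and $\hat z$. It follows that
\begin{equation}
R_0=\hat r,\quad R_1=\hat x\hat r,\quad R_2=\zeta\hat x\hat z\hat r,\quad R_3=\hat z\hat r
\end{equation}
are reflections. Their product is $\zeta\hat x^{-1}\hat x\hat z\hat z^{-1}=\zeta I$. The recursion $A_0=I$, $A_{j+1}=e^{i\alpha}A_jR_j$ therefore closes after four steps. Finally, write $j=j_0+2j_1$ and tensor $A_j$ with the tags $Z^{j_0}\otimes Z^{j_1}$. This makes the family orthogonal and keeps the form of Eq.~(\ref{cycle}). \eop

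A query to an $\alpha$-cycle with a Pauli operator $G$ gives, for outcome $m$,
\begin{align}
K&\propto G_{[0]}\otimes A_m+e^{i\alpha}G_{[1]}\otimes A_mR_m\nonumber\\
&=e^{i\alpha/2}\sum_{f=0,1}G^fe^{-i\alpha G/2}\otimes A_m(R_m)_{[f]} .\label{rotation}
\end{align}
This is a framed implementation of $e^{-i\alpha G/2}$ with two ebits. The attack now runs as follows.

\textit{Step 1.} $B_2$ rounds $\phi$ to the nearest multiple $\phi'$ of $\pi/q$. He prepares the state of Eq.~(\ref{program}) for a $(-\phi')$-cycle and sends $M_1$ to $B_1$.

\textit{Step 2.} At the same time $B_1$ queries with the operator $Z$ of the intercepted qubit and obtains $m$. He measures $X$ on that qubit, obtains $(-1)^o$, and sends $m$ and $o$ to $B_2$.

\textit{Step 3.} After the exchange $B_1$ measures $A_mR_mA_m^\dag$ on $M_1$, and $B_2$ measures $R_m^T$ on $M_2$. Both obtain $(-1)^f$ and answer $o\oplus f$.

By Eq.~(\ref{rotation}) the common answer is the outcome of a measurement along the equatorial axis with azimuth $\phi'$. It is wrong with probability $\sin^2[(\phi-\phi')/2]\le(\pi/4q)^2$. This proves the planar part of Theorem~\ref{main}.

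\textit{Remark.} With scalar amplitudes $A_j=e^{ij\alpha}$, the query is a familiar way of retrieving a stored phase gate \cite{VMC}. It goes wrong where the register wraps around, so its accuracy is limited by the size of $W$. Commuting reflections would not help, since they force $e^{4i\alpha}=\pm1$. Non-commuting reflections absorb any phase. They cannot all be measured by $B_2$ in advance, but after the exchange only one of them is needed.

\section{Cheating in the general case\label{sphere}}

A general basis is mapped to the $Z$ basis by $e^{i\theta Y/2}e^{i\phi Z/2}$. We cannot just use Eq.~(\ref{rotation}) twice, because the error $Z^f$ of the first rotation reverses the sense of the second.

If $B_2$ knew $f$ as a function of $m$, he could prepare one program for each value of $m$ and let $B_1$ pick the right one, as in Refs.~\cite{Vaidman,Clark,Speelman}. In our case $f$ is the value of one of four incompatible observables. An operation controlled by one of them would disturb the others. We avoid this by controlling only on \emph{spare copies} of $\cH$, which are then permuted with the original.

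\subsection{Rotation adapted to a frame}

Suppose that the errors in Eq.~(\ref{framed}) lie in the group generated by independent Pauli operators $P_1,\ldots,P_r$. The frame is then described by commuting reflections $R_1,\ldots,R_r$ on $\cH$. The error $P^p=P_1^{p_1}\cdots P_r^{p_r}$ occurs on the joint eigenspace $R_i=(-1)^{p_i}$.

Take four copies of $\cH$, labelled by $a\in\bA=\mathbb{Z}_2^2$. Copy $0$ is the original, and $O^{(a)}$ denotes an operator $O$ acting on copy $a$. For $g\in\bA$ let $T_g$ permute the copies, with $T_gO^{(a)}=O^{(a+g)}T_g$. Add a \emph{work space} that holds an $\alpha$-cycle $A_j$, tags $\kappa_1,\ldots,\kappa_r$, and two more tags $\tau_1,\tau_2$. We write $\tau^g=\tau_1^{g_1}\tau_2^{g_2}$.

Fix a Pauli operator $G$. Let $S$ and $\kappa$ be the products of the $R_i$ and of the $\kappa_i$, respectively, over those $i$ for which $P_i$ anticommutes with $G$. For $b\in\mathbb{Z}_2^r$ and $g\in\bA$ define
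\begin{align}
E_b&=\prod_{i=1}^r(R_i^*)^{b_i},& R_i^*&=\kappa_i\prod_{a\neq0}R_i^{(a)},\\
D_0&=\kappa\prod_{a\neq0}S^{(a)},& D_g&=\tau^gS^{(g)}\quad(g\neq0).
\end{align}
The operators $E_b$, $D_g$ and $A_j$ commute with one another when they carry different letters. Crucially, \emph{none of them acts on copy $0$}.

\begin{lemma}\label{adapt}
Given the program $T_gD_gE_bA_j$, an operation of $B_1$ that depends only on $G$ and the $P_i$ turns a framed implementation of $U$ into one of $e^{-i\alpha G/2}U$. The new frame acts on the four copies and the work space, and it depends on only four of the new outcome bits.

The unitary $\Gamma$ may act on any of the factors. One may also replace $T_g$ by $T_g\otimes T'_g$, where $T'$ is any representation of $\bA$ on further factors, on which the new frame then acts as well.
\end{lemma}

\textit{Proof.} The operation has three steps.

\textit{Step 1 (symmetrizing the frame).} For each $i$, $B_1$ queries the index $b_i$ with $P_i$. By Eq.~(\ref{query}), this applies $\pm P_i^{p_i^*}$ to $Q$ on the eigenspace $R_i^*=(-1)^{p_i^*}$. The total error is now given by the commuting reflections
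\begin{equation}
\hat R_i=R_i^{(0)}R_i^*=\kappa_i\prod_{a\in\bA}R_i^{(a)} .
\end{equation}
Let $\hat\Pi_p$ be their joint eigenprojectors. The signs form a unitary that commutes with the $\hat\Pi_p$, so
\begin{equation}
K\propto\sum_pP^pU\otimes\hat\Pi_p\Gamma_1
\end{equation}
for some unitary $\Gamma_1$. Each $\hat\Pi_p$ commutes with every $T_g$. On the range of $\hat\Pi_p$, the reflection $\hat S=\kappa\prod_{a\in\bA}S^{(a)}$ takes the value $s=\pm1$ for which $P^pG=sGP^p$.

\textit{Step 2 (reversing the cycle).} The definitions give
\begin{equation}\label{key}
T_gD_g=S^{(0)}\,\hat S^{\,\delta_{g,0}}\,\rho(g),\qquad\rho(g)=\tau^gT_g .
\end{equation}
For $g\neq0$ this is the relation $T_gS^{(g)}=S^{(0)}T_g$, and for $g=0$ it is $D_0=S^{(0)}\hat S$. With or without the factor $T'_g$, $\rho$ is a representation of $\bA$ that commutes with the $\hat\Pi_p$. Let $\Xi_\chi$ project onto the subspace where $\rho(g)=(-1)^{\chi\cdot g}$.

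$B_1$ holds the index $j=j_0+2j_1$ of the cycle in two qubits. He applies a Hadamard gate to the qubit $j_1$. He then queries the index $g$ with the standard basis value $y\in\bA$ of these two qubits, obtains $c\in\bA$, and repeats the Hadamard gate.

By Eq.~(\ref{key}), the query applies $S^{(0)}$ to $M_1$ and, on the range of $\hat\Pi_p\Xi_\chi$, the diagonal gate
\begin{equation}
|y\rangle\mapsto s^{\,\delta_{y,c}}(-1)^{\chi\cdot(y+c)}|y\rangle .
\end{equation}
Modulo $2$, $\delta_{y,c}$ is $y_1y_2$ plus an affine function of $y$. The gate is therefore $\pm Z^\mu\otimes Z^\nu$, followed by a controlled-$Z$ if $s=-1$. The bits $\mu$ and $\nu$ are determined by $s$, $\chi$ and $c$.

The Hadamard gates turn $Z^\nu$ into $j\mapsto j+2\nu$. They turn the controlled-$Z$ into a CNOT from $j_0$ to $j_1$, which is the map $j\mapsto-j$. Up to an overall sign, the cycle has been replaced by
\begin{equation}
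A'_j=(-1)^{\mu j}A_{sj+2\nu}.
\end{equation}
By Eq.~(\ref{cycle}) and its adjoint, this is an $s\alpha$-cycle. Call its reflections $R'_j$.

\textit{Step 3 (rotating).} $B_1$ queries the index $j$ with $G$ and obtains $m$. Equation~(\ref{rotation}) gives
\begin{equation}
K\propto\sum_{p,\chi,f}G^fe^{-is\alpha G/2}P^pU\otimes J_{p\chi f}\,\Gamma_1 ,
\end{equation}
where, up to a phase,
\begin{equation}
J_{p\chi f}=S^{(0)}\hat\Pi_p\Xi_\chi\otimes A'_m(R'_m)_{[f]} .
\end{equation}
Here $s$, $A'_m$ and $R'_m$ depend on $p$ and $\chi$. The $J_{p\chi f}$ are partial isometries that satisfy Eq.~(\ref{partial}), as one sees by summing over $f$ first. Moreover $e^{-is\alpha G/2}P^p=P^pe^{-i\alpha G/2}$. So $K$ is a framed implementation of $e^{-i\alpha G/2}U$. Its frame is built from the $J_{p\chi f}J_{p\chi f}^\dag$, which involve no new outcomes other than $c$ and $m$. \eop

\subsection{The attack with sixteen EPR pairs}

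$B_2$ rounds the angles to the nearest multiples $\theta'$ and $\phi'$ of $\pi/q$. Let $A_j$ be a $(-\phi')$-cycle on a space $\cH$ of dimension $4q$. A query with $Z$ produces one of four frames on $\cH$, labelled by the outcome $m\in\mathbb{Z}_4$. Each has $r=1$ and $P_1=Z$.

\textit{Step 1.} $B_2$ takes $256$ copies of $\cH$, labelled by $\bA^4$. We call the four copies whose labels vanish outside coordinate $m$ the $m$th \emph{line}. The four lines meet only in copy $0$. On line $m$, with its own three tags, he defines the operators $D^{[m]}_g$ and $E^{[m]}_b$ of Lemma~\ref{adapt} for the $m$th frame and $G=Y$. He also takes a single $(-\theta')$-cycle $\tilde A_k$ on a separate factor. His program is
\begin{equation}\label{sixteen}
T_{\vec g}\,\Big(\prod_{m=0}^3D^{[m]}_{g_m}E^{[m]}_{b_m}\Big)A_j^{(0)}\otimes\tilde A_k ,
\end{equation}
where $T_{\vec g}$ translates the labels of all the copies by $\vec g=(g_0,\ldots,g_3)\in\bA^4$.

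The index consists of $\vec g$, $\vec b$, $j$ and $k$, which have $8+4+2+2=16$ bits. The family is orthogonal. Different $\vec g$ are separated by the tags $\tau$, and for equal $\vec g$ different $\vec b$ are separated by the tags $\kappa$. In the remaining case, the orthogonality of the two cycles applies.

\textit{Step 2.} $B_1$ queries $j$ with $Z$ and obtains $m$. He measures $g_{m'}$ and $b_{m'}$ in the standard basis for every $m'\neq m$.

These measurements have two effects. The factors $D^{[m']}E^{[m']}$ become a known unitary that does not touch line $m$ or its tags, so it can be absorbed in $\Gamma$. The translation $T_{\vec g}$ splits into a known translation on the left, which is harmless, and a translation by $g_m$ in coordinate $m$. The latter acts as $T_{g_m}$ on line $m$ and as a representation $T'_{g_m}$ on the other copies.

\textit{Step 3.} The remaining indices $g_m$, $b_m$ and $k$ thus carry the program of Lemma~\ref{adapt}. $B_1$ applies the operation of that lemma, which gives a framed implementation of $e^{i\theta'Y/2}e^{i\phi'Z/2}$. He measures $Z$ on the qubit and sends all his outcomes to $B_2$.

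\textit{Step 4.} After the exchange both cheaters measure the frame and correct the result.

Their common answer is the outcome of a measurement along the axis $(\theta',\phi')$. This axis makes an angle of at most $\pi/q$ with $\vec n$, so they fail with probability at most $\sin^2(\pi/2q)$. The message $M_1$ has $257\log_2(4q)+12$ qubits. This completes the proof of Theorem~\ref{main}.

\section{Principle of the cheating schemes\label{principle}}

The modified protocol was designed so that Pauli errors do not preserve its code states. Our attacks get around this by moving the errors to the end. The intended unitary is applied exactly, and is followed by a Pauli error that neither cheater knows until the messages have crossed. The precision of the angles is stored in $M_1$ and $M_2$, whose entanglement $B_2$ creates locally. Nothing in this mechanism is specific to one qubit.

\subsection{Two-qubit gates}

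Up to local unitaries before and after it, any two-qubit gate is a product of three rotations generated by $X\otimes X$, $Y\otimes Y$ and $Z\otimes Z$ \cite{KC}. Let $B_2$ apply his initial local unitary and teleport his qubit to $B_1$. The teleportation error is known to $B_2$ and only changes the signs of the three angles. The three generators commute, so the error of one rotation does not affect the others. Three cycles on separate factors therefore give a framed implementation.

Hence \emph{seven EPR pairs implement every two-qubit gate to arbitrary accuracy}, and exactly if its three angles are rational multiples of $\pi$. In particular, a fixed Schmidt rank supports infinitely many locally inequivalent gates exactly. The bound on the message size in Ref.~\cite{FGMS} cannot be dropped.

\subsection{Arbitrary circuits}

\begin{theorem}\label{circuit}
Fix $n$-qubit Pauli operators $G_1,\ldots,G_L$. With at most $L\,64^L+(2n+4)16^L$ ebits, the cheaters have a framed implementation of
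\begin{equation}\label{product}
U=e^{-i\alpha_LG_L/2}\cdots e^{-i\alpha_1G_1/2}
\end{equation}
for any multiples $\alpha_t$ of $\pi/q$ known only to $B_2$. The input may carry a Pauli error known only to $B_2$. The shared state and the operation of $B_1$ do not depend on $q$. For fixed $n$ and $L$, $M_1$ has $O(\log 2q)$ qubits.
\end{theorem}

\textit{Proof.} We apply Lemma~\ref{adapt} $L$ times with $r=2n$. The frame after $t$ rotations depends on a history $h$ of $4t$ outcome bits, so $B_2$ provides a program for every history with $t<L$.

Build $\cH$ from identical \emph{cells}, each large enough to be a work space. A history $h$ of $t$ rotations has a set $\Omega_h$ of $\ell_t=(4^t-1)/3$ cells on which its frame acts. It also \emph{owns} $3\ell_t+1=4^t$ further cells, namely three spare copies of $\Omega_h$ and one work cell. No cell has two owners. For each of the sixteen continuations of $h$, the frame acts on $\Omega_h$ together with the cells owned by $h$. The total number of cells is
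\begin{equation}
N=\sum_{t<L}64^t<64^L/63 .
\end{equation}
For the empty history, $\Omega_h$ is empty and the $R_i$ are signs that describe the input error. Lemma~\ref{adapt} defines all the other frames recursively.

Let $C^h_{\beta_h}=D_gE_bA_j$ be the operator of Lemma~\ref{adapt} for the history $h$ and the next rotation. Its index $\beta_h=(g,b,j)$ has $2n+4$ bits, and it acts only on cells owned by $h$. The operator $T_g$ of the lemma is a permutation $\gamma^h_g$ of cells. For any permutation $\sigma$ of the $N$ cells, let $T_\sigma$ be the corresponding unitary. The program of $B_2$ is
\begin{equation}\label{bigprogram}
A_{\sigma,\beta}=T_\sigma\prod_hC^h_{\beta_h}.
\end{equation}
Appendix~\ref{orth} shows how to make this family orthogonal without changing its index set.

When $B_1$ reaches the history $h$, he applies
\begin{equation}
|\sigma\rangle|g\rangle\mapsto|\sigma(\gamma^h_g)^{-1}\rangle|g\rangle
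\end{equation}
to the index $\sigma$ and the part $g$ of $\beta_h$. Because $\sigma$ is in a uniform superposition, this replaces $T_\sigma$ by $T_\sigma T_{\gamma^h_g}$ in the program. Everything applied at earlier rotations acts on $\Omega_h$, and so commutes with $C^h_{\beta_h}$. Apart from the factor $T_\sigma$ on the far left, the index $\beta_h$ now carries exactly the program of Lemma~\ref{adapt}. $B_1$ applies the operation of that lemma and moves on to the next history.

At the end he measures $\sigma$ and all unused indices in the standard basis. This only multiplies $K$ by known unitaries of $\cH$. The cost is at most $\log_2N!+(2n+4)16^L$ ebits, and $\log_2N!\le L\,64^L$. Each cell has dimension $q$ times a factor that depends only on $n$ and $L$. \eop

\begin{corollary}\label{channel}
Let a bipartite channel have a unitary dilation on $n$ qubits. For every $\varepsilon>0$, it can be implemented with one simultaneous exchange of messages and diamond norm error at most $\varepsilon$, using $2^{O(4^n)}$ ebits. This bound does not depend on $\varepsilon$. For fixed $n$ the messages have $O(\log 1/\varepsilon)$ qubits, and the channel need only be known in advance of the exchange to $B_2$.
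\end{corollary}

\textit{Proof.} There is a fixed circuit of $O(4^n)$ CNOT gates and single-qubit rotations whose angles can be set to give any $n$-qubit unitary up to a phase \cite{SBM}. A CNOT is itself a product of three Pauli rotations up to a phase, so the dilation has the form of Eq.~(\ref{product}) with fixed $G_t$ and $L=O(4^n)$. Rounding the angles to multiples of $\pi/q$ changes the channel by at most $L\pi/2q$. Let $B_2$ teleport his input to $B_1$, who adds the ancillas, and apply Theorem~\ref{circuit}. $B_1$ then discards the environment and sends $B_2$ his share of the output. \eop

\textit{Remark.} The dependence on $n$ in Corollary~\ref{channel} is doubly exponential, and so is worse than that of Ref.~\cite{BK}. The gain is that $\varepsilon$ has disappeared from the entanglement cost.

\section{Security against weaker cheaters\label{security}}

Our planar attack uses a shared pair of four-level systems and a quantum message from $B_2$. We now show that the modified protocol keeps a nonzero detection probability if the cheaters have only a pair of qubits, or lack that message.

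\begin{theorem}\label{lower}
Let the axis be drawn from a distribution without atoms, such as the uniform distribution on the sphere or on a great circle. The infimum of the average failure probability is strictly positive over each of the following classes of strategies.

(i) The shared state has Schmidt number at most $2$, and the messages are arbitrary.

(ii) The shared state has Schmidt number at most a fixed $d$, and the message of $B_2$ is classical.
\end{theorem}

No bound is placed on the local memories or on the size of the messages. Part (i) extends the qubit result of Ref.~\cite{LauLo} to quantum messages and to approximate cheating. With Theorem~\ref{main}, it shows that exactly two EPR pairs are needed in the planar case.

\textit{Proof.} Suppose that a sequence of strategies, labelled by $k$, has failure probability tending to zero. By convexity the shared states may be taken to be pure. After passing to a subsequence, the failure probability tends to zero for almost every axis. There are infinitely many such axes, and we call them \emph{good}.

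Let each cheater keep the environment of his operation, so that he applies an isometry whose two outputs end up on side $1$ and side $2$. Let $\Psi_{i,k}$ be the channel of $B_1$ from $QW$ to side $i$. In case (ii) we adjoin to $W$ a second $d$-level system, which is passed untouched to side $2$.

The seminorms $x\mapsto\|\Psi_{i,k}(x)\|_1$ are uniformly bounded on a fixed finite-dimensional space, so they converge along a further subsequence. Let $\cN_i$ be the null space of the limit. It is closed under adjoints.

We use a standard consequence of Uhlmann's theorem \cite{Watrous}. For bipartite pure states $|\xi\rangle$ and $|\eta\rangle$, the reduction of $|\xi\rangle\langle\eta|$ to one side has trace norm equal to the fidelity of their reductions to the other side. So this cross term vanishes in the limit exactly when the other side can tell the states apart with vanishing error.

The next lemma is a limiting form of the argument of Miller and Alnawakhtha \cite{MA}. It is proved in Appendix~\ref{finite}.

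\begin{lemma}\label{lemfinite}
Only finitely many axes admit a unit vector $|w\rangle$ such that
\begin{equation}\label{hidden}
|v_0\rangle\langle v_1|\otimes|w\rangle\langle w|\in\cN_1\cap\cN_2 .
\end{equation}
\end{lemma}

It remains to produce such a vector for all but finitely many good axes.

\textit{Case (ii).} Fix a good axis. For each $k$, choose a value of the message of $B_2$ for which the conditional failure probability is at most its mean. Given this value the shared state is pure. Up to an isometry on side $2$, it is a unit vector $|w_k\rangle$ of the enlarged $W$. Both sides distinguish the inputs $|v_u\rangle|w_k\rangle$ with vanishing error, so any limit point of the $|w_k\rangle$ satisfies Eq.~(\ref{hidden}).

\textit{Case (i).} Write the shared state as $\sum_{a=0,1}\Lambda_k|a\rangle\otimes|a\rangle$. We may assume that $\Lambda_k\to\Lambda\neq0$. Fix a good axis, and let $\Theta_{i,k}$ be the channel of $B_2$ from his qubit to side $i$. Along a subsequence, the seminorms $\|\Theta_{i,k}(\cdot)\|_1$ converge. Their limiting null spaces consist of traceless matrices and are closed under adjoints. They are therefore spanned by the matrices $\vec z\cdot\vec\sigma$ with $\vec z$ in subspaces $\cZ_i\subseteq\mathbb{R}^3$.

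Let $t$ be any matrix with $\Tr(t\,\vec z\cdot\vec\sigma)=0$ for all $\vec z\in\cZ_i$. On a complement of the null space, $\Theta_{i,k}$ is uniformly bounded below for large $k$. By the Hahn--Banach theorem there are uniformly bounded operators $O_k$ with $\Tr[O_k\Theta_{i,k}(x)]\to\Tr(tx)$ for all $x$. Since the axis is good, the cross term on side $i$,
\begin{equation}
\sum_{a,b}\Psi_{i,k}\big(|v_0\rangle\langle v_1|\otimes\Lambda_k|a\rangle\langle b|\Lambda_k^\dag\big)\otimes\Theta_{i,k}(|a\rangle\langle b|),
\end{equation}
tends to zero in trace norm. Taking the partial trace against $O_k$ gives
\begin{equation}\label{slice}
|v_0\rangle\langle v_1|\otimes\Lambda t^T\Lambda^\dag\in\cN_i .
\end{equation}

Suppose that $\cZ_i=0$ for two non-parallel good axes and the same $i$. Then Eq.~(\ref{slice}) holds for all $t$ and for both axes. The operators $|v_0\rangle\langle v_1|$ of the two axes and their adjoints span the traceless matrices. So $\cN_i$ contains $x\otimes\Lambda t\Lambda^\dag$ for every traceless $x$ and every $t$. The state of side $i$ is then asymptotically independent of $u$, which is impossible for a good axis. Hence $\cZ_1$ and $\cZ_2$ are both nonzero for all but finitely many good axes.

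For such an axis we claim that $\cZ_1+\cZ_2\neq\mathbb{R}^3$. This is clear if both spaces are lines. Otherwise one of them, say $\cZ_1$, contains the plane orthogonal to some unit vector $\vec z$. The cross term between the two eigenstates of $\vec z\cdot\vec\sigma$ then vanishes on side $1$, so side $2$ distinguishes these states. Its optimal observables, pulled back by $\Theta_{2,k}$, converge to $\vec z\cdot\vec\sigma$. It follows that $\cZ_2\perp\vec z$. If $\cZ_1=\mathbb{R}^3$ this would hold for every $\vec z$ and force $\cZ_2=0$. So $\cZ_1$ is that plane and contains $\cZ_2$, which proves the claim.

Now take a unit vector $\vec z$ orthogonal to $\cZ_1+\cZ_2$. Equation~(\ref{slice}) holds on both sides for $t=(I\pm\vec z\cdot\vec\sigma)/2$. For at least one sign, $\Lambda t^T\Lambda^\dag$ is a nonzero positive operator of rank one. This gives Eq.~(\ref{hidden}).

In both cases we have contradicted Lemma~\ref{lemfinite}. \eop

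\section{Summary\label{summary}}

We have shown that a continuous choice of basis does not force cheaters to share much entanglement. Sixteen EPR pairs defeat the modified protocol of Refs.~\cite{LauLo,KMS} at every accuracy, and two defeat its planar version. For every fixed bipartite channel, the entanglement cost stays bounded as the error goes to zero. The attacks rest on writing a phase as a product of four reflections, and on Eq.~(\ref{key}), which lets incompatible observables control a rotation.

The attacks assume that $B_2$ has a noiseless quantum channel to $B_1$. By Theorem~\ref{lower}, some quantum communication is unavoidable. A security proof in which the entanglement cost grows with the accuracy must therefore restrict the messages or some other resource as well.

Several questions are left open. We do not know the least number of EPR pairs for the whole sphere, which lies between two and sixteen. We do not know whether shared qutrits and quantum messages suffice in the planar case. The constants in Theorem~\ref{lower} come from compactness and are not explicit. It would be interesting to make the bound of Corollary~\ref{channel} singly exponential, or even polynomial, while keeping it independent of $\varepsilon$. Finally, our frames can be read on only two sides, so our results do not cover protocols with three or more reference stations.

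\appendix

\section{Orthogonality of the program\label{orth}}

Here we complete the proof of Theorem~\ref{circuit}. Give each cell an extra factor $\mathbb{C}^N$, whose basis states we call \emph{names}. Every operator in the construction is a linear combination of products of cell permutations and operators that act trivially on the names. All of them preserve the subspace in which the $N$ cells have distinct names. We take $\cH$ to be this subspace, on which the operator identities of the proof remain valid.

Write $C_\beta=\prod_hC^h_{\beta_h}$ and $\gamma=\sigma^{-1}\sigma'$. Then
\begin{equation}
\Tr A_{\sigma,\beta}^\dag A_{\sigma',\beta'}=\Tr\,T_\gamma C_{\beta'}C_\beta^\dag .
\end{equation}
If $\beta=\beta'$ and $\gamma$ is not the identity, then $T_\gamma$ changes every assignment of distinct names, so the trace vanishes.

Suppose instead that $\beta_h\neq\beta'_h$ for some $h$, and consider the work cell owned by $h$. The operator $C_{\beta'}C_\beta^\dag$ does not change its name. If $\gamma$ moves this cell, then $T_\gamma$ does change the name, and the trace vanishes.

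If $\gamma$ fixes the cell, the whole operator is a tensor product of an operator on its work space and an operator on everything else. The first factor is traceless. This follows from the tags $\tau$ if $g\neq g'$, from the tags $\kappa_i$ if $g=g'$ and $b\neq b'$, and from the orthogonality of the cycle otherwise. Hence Eq.~(\ref{bigprogram}) is a program.

\section{Finiteness of the set of axes\label{finite}}

Here we prove Lemma~\ref{lemfinite}, following Ref.~\cite{MA}. Let $\xi,\eta,\xi',\eta'$ be unit vectors of $QW$ such that $|\xi\rangle\langle\eta|$ and $|\xi'\rangle\langle\eta'|$ lie in $\cN_1\cap\cN_2$. Let $\mathcal{V}_k$ be the isometry of $B_1$. By the consequence of Uhlmann's theorem quoted in Section~\ref{security}, there are projectors $F_k$ on side $1$ and $F'_k$ on side $2$ for which the four vectors
\begin{align}
&(I-F_k)\mathcal{V}_k|\xi\rangle,&&F_k\mathcal{V}_k|\eta\rangle,\nonumber\\
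&(I-F'_k)\mathcal{V}_k|\eta'\rangle,&&F'_k\mathcal{V}_k|\xi'\rangle
\end{align}
tend to zero. Since $F_k$ and $F'_k$ commute,
\begin{align}
\langle\xi|\eta'\rangle&=\lim_k\langle\xi|\mathcal{V}_k^\dag F_kF'_k\mathcal{V}_k|\eta'\rangle\nonumber\\
&=\lim_k\langle\xi-\xi'|\mathcal{V}_k^\dag F_kF'_k\mathcal{V}_k|\eta'-\eta\rangle .
\end{align}
Therefore
\begin{equation}\label{quadratic}
|\langle\xi|\eta'\rangle|\le\|\xi-\xi'\|\,\|\eta-\eta'\| .
\end{equation}

Consider the set of pairs $(\vec n,w)$ that satisfy Eq.~(\ref{hidden}). This set is real algebraic, because $|v_0\rangle\langle v_1|$ spans the matrices $(I+\vec n\cdot\vec\sigma)\,x\,(I-\vec n\cdot\vec\sigma)$. It is therefore a finite union of smooth submanifolds, each diffeomorphic to an open cube or a point (Ref.~\cite{BCR}, Proposition 2.9.10).

Take a smooth path in one of these submanifolds, and choose $v_0(t)$ and $v_1(t)$ smoothly along it. Apply Eq.~(\ref{quadratic}) to $\xi=v_0\otimes w$ and $\eta=v_1\otimes w$ at two times $t$ and $t'$. We find
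\begin{equation}
\langle v_0(t)|v_1(t')\rangle\,\langle w(t)|w(t')\rangle=O\big((t-t')^2\big).
\end{equation}
Hence $\langle v_0|\dot v_1\rangle=0$, which says that the axis does not move. The axis is thus constant on each of the finitely many submanifolds. \eop

\end{document}
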